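\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}\newcommand{\cQ}{\mathcal Q}\newcommand{\cM}{\mathcal M}\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}\newcommand{\sD}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\av}{av}\DeclareMathOperator{\Br}{Br}\DeclareMathOperator{\TV}{TV}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation*}{Notation}

\title{The exact rate in the invariance principle for hyperbolic maps and flows, and the best constant in the KMT approximation}
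\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $1$-Wasserstein distance in the weak invariance principle is asymptotic to $c\,n^{-1/2}\log n$, where $c$ is given explicitly by the large deviation rate function. The same $c$ is the best constant in the almost sure invariance principle with error $c\log n$, and it is attained. The results hold for real H\"older observables of Axiom A maps and flows, with no symmetry assumption and no restriction on the third cumulant. They also give the best constant in the Koml\'os--Major--Tusn\'ady theorem for every random walk with all exponential moments.
\end{abstract}

\section{Introduction}

Birkhoff sums of a chaotic system look like Brownian motion on large scales. This paper determines, to first order, how close the two can be brought when the system is uniformly hyperbolic.

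The first rates in the weak invariance principle (WIP) for dynamical systems are due to Antoniou and Melbourne~\cite{AM} and Liu and Wang~\cite{LW}. Paviato~\cite{Pav} treated flows and vector observables, and obtained $n^{-1/4}(\log n)^{3/4}$ in the Prokhorov metric for real observables of uniformly hyperbolic systems. See also~\cite{FV,MW}. These rates do not pass $n^{-1/4}$. In the almost sure invariance principle (ASIP), Korepanov~\cite{Kor} obtained the error $n^\eps$, and Cuny, Dedecker, Korepanov and Merlev\`ede~\cite{CDKM} obtained $O(\log^2n)$. Recently Li and Wu~\cite{LiWu} obtained $n^\eps$ for vector observables, together with Wasserstein rates.

For independent summands with an exponential moment, Koml\'os, Major and Tusn\'ady~\cite{KMT} (KMT) proved the error $O(\log n)$. This was extended to geometrically ergodic Markov chains and to cumulative processes in~\cite{MR,BS}. The order is optimal by an argument of B\'artfai~\cite{Bar}: the steepest increments over windows of length proportional to $\log n$ are governed by the rate function, as in the Erd\H os--R\'enyi law~\cite{ER,DN}, and differ from those of Brownian motion. This gives an explicit lower bound $c\log n$.

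We prove that this lower bound is the exact answer. For example, for the doubling map with the observable $2x-1$, the Wasserstein distance in the WIP is asymptotic to $\frac14n^{-1/2}\log n$. The best constant in the KMT approximation is $\frac14$ both for the simple random walk and for the Poisson process.

The main difficulty is a nonzero third cumulant $\kappa$. It produces an error of order one on each of the $\log n$ scales between $1$ and $n$, and these errors can add up to a multiple of $\log n$ that has nothing to do with steep windows. We show that they can be kept below $\frac16|\kappa|\log n$ (at unit variance), which never exceeds $c\log n$. The key fact is the positivity of an explicit quadratic form (Lemma~\ref{lem:Q}). It provides two ways of transporting the third cumulant, one with error bounded above and one with error bounded below. We choose between them, scale by scale, according to the error accumulated so far.

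Several ingredients are classical: Lindeberg replacement, time reversal of diffusions~\cite{Fol}, Hall's marriage theorem, and the estimation of transport distances by velocity fields~\cite{BB,LNP}. The idea that a divergence equation may have a better bounded solution if that solution is allowed to be nonlinear is due to Bourgain and Brezis~\cite{BoBr}.

Section~\ref{sec:setup} states the results. Section~\ref{sec:mart} checks our hypothesis for maps and flows and proves the lower bound. Section~\ref{sec:red} replaces the dynamics by a smooth random walk. Sections~\ref{sec:gauge} and~\ref{sec:transport} couple this walk with Brownian motion, and Section~\ref{sec:proofs} concludes.

\begin{notation*}
We write $|x|$ for the Euclidean norm and $x_+=\max\{x,0\}$. The constant $C$ may change from line to line, and subscripts indicate additional dependence.
\end{notation*}

\section{Setup and main results}\label{sec:setup}

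\subsection{Maps, flows and random walks}

For random elements $X,Y$ of $C[0,1]$, the $1$-Wasserstein distance $\cW(X,Y)$ is the infimum of $\E\sup_t|X(t)-Y(t)|$ over all couplings. We consider the following processes $(S_t)_{t\ge0}$. Sums are interpolated linearly.
\begin{enumerate}[(i)]
\item Birkhoff sums or integrals of a real H\"older observable of mean zero, for an Axiom A diffeomorphism or flow on a basic set, with the equilibrium state of a H\"older potential. No mixing is assumed.
\item The same for the expanding maps and semiflows of order $p=\infty$ of~\cite{Pav}. These are the systems with a bounded return time to a full-branched Gibbs--Markov map.
\item Partial sums of centred i.i.d.\ variables $X_i$ with $\E e^{\theta X_1}<\infty$ for all $\theta\in\R$.
\end{enumerate}
In each case $P(\theta)=\lim_{t\to\infty}t^{-1}\log\E e^{\theta S_t}$ exists and is analytic. We assume that $\sigma^2=P''(0)>0$ and write $\kappa=P'''(0)$. Let $W$ be a Brownian motion with variance $\sigma^2$, and let $B_n(t)=n^{-1/2}S_{nt}$ for $t\in[0,1]$.

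\subsection{The constant}

Let $I(x)=\sup_\theta(\theta x-P(\theta))$ be the rate function. Define $\Psi\colon\R\to\R$ by
\[
[\Psi(-y),\Psi(y)]=\{x:I(x)\le y^2/2\},\qquad y\ge0 .
\]
For Brownian motion $\Psi(y)=\sigma y$. Put
\begin{equation}\label{eq:c}
c=\sup_{y\ne0}\frac{|\Psi(y)-\sigma y|}{y^2}.
\end{equation}
For $y>0$ we have $\Psi(y)=\inf_{\lambda>0}(y^2/2+P(\lambda))/\lambda$, and similarly for $y<0$. So $\Psi$ is continuous, nondecreasing and $o(y^2)$ at infinity. Near $0$ it is analytic, with $\Psi(y)=\sigma y+\kappa y^2/(6\sigma^2)+O(y^3)$. Hence $|\kappa|/(6\sigma^2)\le c<\infty$. Also $c>0$ unless $P$ is quadratic, and in particular $c>0$ in cases (i) and (ii).

\subsection{Exact rates}

\begin{theorem}\label{thm:wip}
In each of the cases (i)--(iii),
\[
\lim_{n\to\infty}\frac{\sqrt n}{\log n}\,\cW(B_n,W)=c .
\]
\end{theorem}

\begin{theorem}\label{thm:asip}
In each of the cases (i)--(iii), every coupling of $S$ and $W$ satisfies
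\[
\limsup_{t\to\infty}\frac{|S_t-W_t|}{\log t}\ge c\quad\text{almost surely},
\]
and there is a coupling for which equality holds almost surely.
\end{theorem}

Both follow from the next result. Let $\Delta_n=\sup_{t\le n}|S_t-W_t|$.

\begin{theorem}\label{thm:finite}
For every $\eps>0$ there is $\eta>0$ such that, for all large $n$,
\begin{enumerate}[(a)]
\item every coupling satisfies $\PP(\Delta_n<(c-\eps)\log n)\le n^{-\eta}$;
\item some coupling satisfies $\E(\Delta_n-(c+\eps)\log n)_+\le n^{-\eta}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For the simple random walk, $x^2\le2I(x)\le x^2+(2\log2-1)x^4$ on $[-1,1]$. So the quotient in~\eqref{eq:c} is below $\frac15$ while $|\Psi(y)|<1$. Afterwards it equals $(|y|-1)/y^2$, and hence $c=\frac14$. The observable $2x-1$ of the doubling map is cohomologous to a fair sign, so it has the same constant.

For the centred Poisson process of rate one, $I(x)=(1+x)\log(1+x)-x$. Bernstein's inequality gives $0\le\Psi(y)-y\le y^2/6$ for $y>0$. The bounds $s^2/2\le I(-s)\le2(1-\sqrt{1-s})^2$ give $0\le\Psi(y)-y\le y^2/4$ for $y<0$, with equality on the right at $y=-2$. Again $c=\frac14$.
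\end{remark}

\begin{remark}
We treat real observables only, and we use exponential moments of all orders. We do not determine the constant for vector observables, for Young towers with unbounded return time, or in the Prokhorov metric.
\end{remark}

Rescaling $S$, we assume from now on that $\sigma=1$.

\section{Exponential martingales and the lower bound}\label{sec:mart}

\subsection{A multiplicative martingale-coboundary decomposition}

\begin{definition}\label{def:P}
A sequence $(S_k)_{k\ge0}$ with $S_0=0$, adapted to a filtration $(\cF_k)$, \emph{has pressure} $P$ if there are $r_0>0$ and $\cF_k$-measurable variables $h_k(z)$, for $z\in\R\cup\{|z|<r_0\}$, such that
\[
e^{zS_k-kP(z)}h_k(z)\quad\text{is a martingale for each }z .
\]
We require that $P$ is real analytic, that $P$ and $h_k$ are holomorphic on the disc, and that $h_k(0)=1$ and $|h_k-1|\le\frac12$ there. For real $\theta$ we require $C_\theta^{-1}\le h_k(\theta)\le C_\theta$, with deterministic constants independent of $k$.
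\end{definition}

\begin{proposition}
In cases (i)--(iii), $S$ differs by a bounded amount from the linear interpolation of a sequence with pressure $P$.
\end{proposition}

\begin{proof}
In case (iii) take $h_k=1$. In the other cases, up to a bounded error, $S$ is the integral of $V/\varphi$ along the suspension flow with roof $\varphi$ over a two-sided shift with a Gibbs measure. Here $V,\varphi$ are bounded and H\"older, and $\inf\varphi>0$. The shift is a mixing subshift of finite type in case (i)~\cite{Bow,PP}, and the natural extension of the Gibbs--Markov map in case (ii).

By Sinai's lemma~\cite{Bow} we may replace $V$ and $\varphi$ by cohomologous functions of the past $x=(x_j)_{j\le0}$. Passing to a Birkhoff average keeps the roof positive. These changes alter $S$ by a bounded amount. Given $x$, the next symbol is $a$ with a probability $g(xa)$ whose logarithm is locally H\"older. For real $\theta,s$ the operator
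\[
f\mapsto\sum\nolimits_ag(xa)\,e^{\theta V(xa)-s\varphi(xa)}f(xa)
\]
on bounded H\"older functions has a simple isolated leading eigenvalue, with an eigenfunction bounded above and below~\cite{PP,Sar}. The logarithm of this eigenvalue has $s$-derivative at most $-\inf\varphi$. So the eigenvalue equals $1$ for a unique $s=P(\theta)$. The function $P$ and the corresponding eigenfunction $f_\theta$, with $f_0=1$, are analytic.

Let $t_j$ be the time at which lap $j$ ends, and $x^{(j)}$ the past during that lap. Then $e^{zS_{t_j}-t_jP(z)}f_z(x^{(j)})$ is a martingale in $j$. Stop it at $\min\{j:t_j>k\}$. The overshoot $t_j-k$ is bounded, so this gives Definition~\ref{def:P}.
\end{proof}

From now on $S$ has pressure $P$. The definition is preserved, with the same constants, by conditioning on $\cF_k$ and restarting at time $k$. All estimates below are uniform under such conditioning. Couplings of conditional laws are chosen measurably, using~\cite[Corollary 5.22]{Vil}.

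We record three consequences. First, for real $\theta$,
\begin{equation}\label{eq:lap}
\E[e^{\theta(S_{k+j}-S_k)}\mid\cF_k]=e^{jP(\theta)+O_\theta(1)}.
\end{equation}

Second, as $L\to\infty$, the path $t\mapsto(S_{k+Lt}-S_k)/L$ satisfies the large deviation principle (LDP) in $C[0,M]$ with speed $L$ and rate $\int_0^MI(\dot f)$, along any sequence of conditionings on $\cF_k$. Indeed, \eqref{eq:lap} and the G\"artner--Ellis theorem give the finite-dimensional LDP, and Doob's inequality gives exponential tightness. One concludes as for Mogulskii's theorem~\cite[Section 5.1]{DZ}.

Third, let $Z_k$ be conditionally Gaussian given $\cF_k$, with mean $\mu_k=(\log h_k)'(0)$ and variance $\Gamma_k=(\log h_k)''(0)+C_1$, and otherwise independent of everything. The constant $C_1$ is chosen so that $\Gamma_k\ge0$. Its conditional Laplace transform is $e^{C_1z^2/2}h_k(z)(1+O(|z|^3))$. The martingale property gives $|e^{jP(z)}|\le Ce^{jP(\operatorname{Re}z)}$ and, for small complex $z$,
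\begin{equation}\label{eq:close}
\E[e^{z(S_{k+j}-S_k+Z_{k+j})}\mid\cF_k]=e^{\mu_kz+\Gamma_kz^2/2}\bigl(e^{jP(z)}+O(|z|^3e^{jP(\operatorname{Re}z)})\bigr).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:finite}(a)}

Assume $\eps<c$, and choose $y$ with $|\Psi(y)-y|>(c-\eps/2)y^2$. By symmetry let $y>0$. Put $a=y^2/2$ and $j=\lfloor a^{-1}\log n\rfloor$. Choose $x<x'$ strictly between $\Psi(y)$ and $y$, with $x'-x>(c-\eps/2)y^2$.

One of $S,W$ has rate function less than $a$ at $x'$. On each of $\lfloor n/j\rfloor$ consecutive windows of length $j$, its increment exceeds $jx'$ with conditional probability at least $n^{-1+2\eta}$, for some $\eta>0$. So this happens on some window, outside an event of probability $e^{-n^\eta}$.

The other process has rate function greater than $a$ at $x$. By~\eqref{eq:lap}, after decreasing $\eta$, none of its increments on these windows exceeds $jx$, outside an event of probability $n^{-2\eta}$. When both statements hold, $2\Delta_n\ge j(x'-x)$.\qed

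\section{Reduction to a smooth random walk}\label{sec:red}

\subsection{The approximating walk}

Let $\delta\in(0,1)$ and $\tau>0$, and let $\psi$ be smooth with
\begin{equation}\label{eq:psi}
|\psi(y)|\le c_1y^2,\qquad|\psi'|,|\psi''|,|\psi'''|\le K,\qquad\psi'\ge-1+1/K .
\end{equation}
Let $g,g'$ be independent standard Gaussians. For $\alpha\in[0,1]$, let $y^\alpha$ be the variable $g+\alpha\tau^{-1}\psi(\tau g)$ normalised to have mean $0$ and variance $1$. Put
\[
x^\alpha=\sqrt{1-\delta}\,y^\alpha+\sqrt\delta\,g' .
\]
Suppose that $\tau^{-2}$ is an integer. Let $\hat S=\hat S^\circ+\sqrt\delta B$, where $B$ is a standard Brownian motion and $\hat S^\circ$ is an independent piecewise linear walk making a step $\sqrt{1-\delta}\,y^1/\tau$ every $\tau^{-2}$ units of time. Its pressure is $\hat P(\theta)=\tau^2\log\E e^{\theta x^1/\tau}$, and $\hat P''(0)=1$. Define $\hat I$ and $\hat\Psi$ from $\hat P$, and put $c(P,\hat P)=\sup_{y\ne0}|\Psi(y)-\hat\Psi(y)|/y^2$.

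\begin{lemma}\label{lem:walk}
For every $\eps>0$ there are $\delta,K$ such that, for all small $\tau$, some $\psi$ satisfies~\eqref{eq:psi} with $c_1=c+\eps$, and $\hat P'''(0)=\kappa$, and $c(P,\hat P)<\eps$.
\end{lemma}

\begin{proof}
We first show that $c(P,P_j)\to0$ if $P_j$ are smooth convex functions with the same $2$-jet as $P$ at $0$, converging to $P$ pointwise on $\R$ and in $C^3$ near $0$. Fix $\lambda_0$ and let $H$ be $P$ or $P_j$. Restricting $\inf_{\lambda>0}(a+H(\lambda))/\lambda$ to $\lambda\le\lambda_0$ changes it by at most $a/\lambda_0$. The restricted minimiser has $\lambda H'(\lambda)-H(\lambda)\le a$, so $\lambda^2\le C_{\lambda_0}a$. Also $|P_j-P|\le o(1)\lambda^3$ on $[0,\lambda_0]$. So the two infima differ by at most $(1/\lambda_0+o(1))a$, uniformly in $a$. Negative $y$ are treated in the same way.

Now make $\Psi(y)-y$ constant on each side of $[-j,j]$, mollify it outside a fixed neighbourhood of $0$, and multiply it by $1-1/j$. This gives functions $\psi_j$ satisfying~\eqref{eq:psi} with $c_1=c+o(1)$ and some $K=K_j$. Moreover $y+\psi_j(y)\to\Psi(y)$ locally uniformly, and $|\psi_j(y)|\le|\Psi(y)|+|y|+1$. Let $\psi_0$ be smooth, supported in that neighbourhood and equal to $y^2$ near $0$. Take $\psi=\psi_j+\beta\psi_0$ and $\delta=1/j$. By Laplace's method, as $\tau\to0$,
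\[
\hat P(\theta)\to\delta\theta^2/2+\sup\nolimits_y\bigl(\sqrt{1-\delta}\,\theta(y+\psi(y))-y^2/2\bigr),
\]
uniformly for small $\beta$. The convergence holds pointwise, and in $C^3$ on a neighbourhood of $0$ independent of $j$, because there the maximum is unique, nondegenerate and attained at $|y|\le4|\theta|$.

As $j\to\infty$ and $\beta\to0$, the limit tends in the same sense to $\sup_y(\theta\Psi(y)-y^2/2)=P(\theta)$. Its third derivative at $0$ is $(1-\delta)^{3/2}((1-\delta)\kappa+6\beta)$. For large $j$ and small $\tau$, the intermediate value theorem gives $\beta=O(1/j)$ with $\hat P'''(0)=\kappa$.
\end{proof}

The rest of this section proves the following.

\begin{proposition}\label{prop:compare}
There is an absolute constant $C_0$ with the following property. If $\hat P'''(0)=\kappa$ and $c(P,\hat P)<\eps$, then for large $n$ there is a coupling with
\[
\PP\bigl(\sup\nolimits_{t\le n}|S_t-\hat S_t|>C_0\eps\log n\bigr)\le n^{-3}.
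\]
\end{proposition}

Fix a large $M$, and then let $n\to\infty$. Let $\ell$ be the least multiple of $\tau^{-2}$ above $M\log n$, and put $L=\ell/M$. In this section $C$ may depend on $S$ and $\hat S$, but not on $M$ or $n$.

\subsection{Coupling the future of a block}

Let $V$ satisfy, for small complex $z$ and some $\Gamma\in[0,C]$,
\begin{equation}\label{eq:V}
\E e^{zV}=e^{\Gamma z^2/2}\bigl(e^{\ell P(z)}+\rho(z)\bigr),\qquad|\rho(z)|\le C|z|^3e^{\ell P(\operatorname{Re}z)} .
\end{equation}
Let $\hat V$ satisfy the same with $\hat P$ and the same $\Gamma$. Put $u_1=\ell+\Gamma$ and $u_0=u_1+\delta\ell$. For $u\ge u_0$ let $Y_u=V+B_{u-u_1}$, with $B$ independent of $V$, and define $\hat Y$ likewise. Write $s_u^2=(L+\log u)/u$. This is decreasing in $u$, and at most $C/M$.

\begin{lemma}\label{lem:future}
There is a coupling such that, outside an event of probability $n^{-6}$, for all $u\ge u_0$,
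\[
|Y_u|,|\hat Y_u|\le10us_u,\qquad|Y_u-\hat Y_u|\le C(s_u^2+\ell s_u^3).
\]
\end{lemma}

\begin{proof}
The first bound follows from Chernoff's inequality for $V$, and from the reflection principle for $B$ on dyadic ranges of $u$.

\emph{Step 1.} Let $p_u$ be the density of $Y_u$, and put $G_u=(p_u'/p_u)(Y_u)$ and $U_u=uG_u+Y_u$. We work in the decreasing filtration generated by $(Y_{u'})_{u'\ge u}$. The variable $-G_u$ is the conditional expectation of $B_{u-u_1}/(u-u_1)$, so $G$ is a reversed martingale. For $u<u'$, the Brownian bridge formula shows that $Y_u$ has conditional expectation $Y_{u'}+(u'-u)G_{u'}$ given the future of $u'$. It follows that $U_u$ and $Y_u/u-\int_u^\infty U_w w^{-2}\,dw$ are reversed martingales. The latter is continuous, tends to $0$ at infinity, and has quadratic variation $1/u$. By L\'evy's theorem and time inversion,
\begin{equation}\label{eq:innov}
Y_u-u\int_u^\infty U_w w^{-2}\,dw,\qquad u\ge u_0,
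\end{equation}
is a Brownian motion restricted to $[u_0,\infty)$. We couple $Y$ and $\hat Y$ so that these Brownian motions coincide.

\emph{Step 2.} We claim that for $|y|\le10us$, where $s=s_u$,
\begin{equation}\label{eq:score}
u\,p_u'(y)/p_u(y)+y=\frac{\ell\kappa}{2u^2}(y^2-u)+O(s^2+\ell s^3).
\end{equation}
Write $R(z)=P(z)-z^2/2$ and $\E e^{zY_u}=e^{uz^2/2}\Phi(z)$, so that $\Phi=e^{\ell R}+e^{-\ell z^2/2}\rho$ near $0$. Choose $\theta$ with $u\theta+\ell R'(\theta)=y$. Then $\theta=y/u+O(\ell s^2/u)$. By Fourier inversion on the line $z=\theta+i\xi$ and integration by parts, the left side of~\eqref{eq:score} equals
\[
\int e^{uz^2/2-zy}\Phi'(z)\,d\xi\Big/\int e^{uz^2/2-zy}\Phi(z)\,d\xi .
\]
Divide both integrands by $e^{u\theta^2/2+\ell R(\theta)-\theta y}$, and fix a small $r>0$. Since $u-u_1\ge u/C$, the region $|\xi|>r$ contributes $O(e^{-u/C})$. For $|\xi|\le r$, the factor $e^{uz^2/2+\ell R(z)-zy}$ becomes
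\[
e^{-u\xi^2/2}+O\bigl(\ell(s+|\xi|)\xi^2e^{-u\xi^2/4}\bigr).
\]
In the numerator it is multiplied by $\ell R'(z)=\ell\kappa z^2/2+O(\ell|z|^3)$.

Cauchy's estimate with radius $\min\{|z|,1/(\ell|z|)\}$ gives $|\rho'(z)|\le C(|z|^2+\ell|z|^4)e^{\ell P(\theta)}$. So the terms containing $\rho$ are $O(|z|^3e^{-u\xi^2/C})$ in the denominator, and $O((|z|^2+\ell|z|^4)e^{-u\xi^2/C})$ in the numerator. Now use $u^{-1/2}\le s$ and $\ell\le u$. In units of $\sqrt{2\pi/u}$, the denominator is $1+O(s)$ and the numerator is $\frac12\ell\kappa(\theta^2-1/u)+O(s^2+\ell s^3)$. This proves~\eqref{eq:score}.

\emph{Step 3.} On the event of the first bound, \eqref{eq:score} gives $|U_u|,|\hat U_u|\le C\ell s_u^2$. By~\eqref{eq:innov}, $|Y_u-\hat Y_u|\le C\ell s_u^2$. The main term of~\eqref{eq:score} is the same for both processes, so $|U_u-\hat U_u|\le C(s_u^2+\ell s_u^3)$. Apply~\eqref{eq:innov} again.
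\end{proof}

\subsection{Coupling inside a window}

\begin{lemma}\label{lem:hall}
Let two families of laws on a separable Banach space satisfy LDPs with speed $L$ and convex good rate functions $J,\hat J$ that vanish only at $0$. Suppose that $\{J\le a\}$ and $\{\hat J\le a\}$ are within Hausdorff distance $r$ for all $a\le8$. Then for large $L$ the laws can be coupled within distance $r+6\eps$, outside an event of probability $e^{-6L}$.
\end{lemma}

\begin{proof}
Cover $\{J\le9\}\cup\{\hat J\le9\}$ by finitely many open $\eps$-balls, the first centred at $0$. Make them disjoint, obtaining cells $E_0,E_1,\dots$, and add the complement as a last cell. Let $m$ be the number of cells, and $p_i,\hat p_i$ their masses. Call $(i,j)$ \emph{allowed} if $\min\{p_i,\hat p_j\}\le e^{-7L}$, or if all points of $E_i$ and $E_j$ are within $r+6\eps$ of each other. The pair $(0,0)$ is allowed.

Each $i\ne0$ has an allowed partner $j$ with $\hat p_j\ge mp_i$. If $p_i\le e^{-7L}$, take $j=0$. Otherwise let $f$ minimise $J$ on $\bar E_i$, with value $a\in(0,8]$. Take $\hat f$ within $r$ of $f$ with $\hat J(\hat f)\le a$, and take $s>0$ with $s\|\hat f\|\le\eps$. By convexity, the $\eps$-ball around $(1-s)\hat f$ has mass at least $e^{-L((1-s)a+o(1))}$, while $p_i\le e^{-L(a-o(1))}$. The heaviest cell meeting this ball is a partner. The same holds with the two laws exchanged.

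Hall's condition follows for sets of indices not containing $0$. For a set containing $0$, apply the exchanged statement to the complement of its set of neighbours. So there is a coupling supported on allowed pairs. The pairs allowed because of small mass carry at most $m^2e^{-7L}$.
\end{proof}

Let $X$ be a random path on $[0,2\ell]$ that is the sum of two independent parts. One is a Brownian motion of variance $\delta$ run during $[\ell,2\ell]$. The other, with time and space divided by $L$, satisfies the LDP with rate $\int_0^MI(\dot f)$ on paths constant on $[M,2M]$. Let $\hat X$ be of the same form with $\hat I$.

\begin{lemma}\label{lem:window}
Let $|y|\le15\sqrt M$ and $|y-\hat y|\le CM^{-1/2}$. For $M$ large and then $L$ large, the laws of $X$ given $X_{2\ell}=Ly$ and of $\hat X$ given $\hat X_{2\ell}=L\hat y$ can be coupled within uniform distance $510\eps L$, outside an event of probability $e^{-6L}$.
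\end{lemma}

\begin{proof}
It suffices to argue along sequences on which $y$ and $\hat y$ converge. This also gives uniformity in any earlier conditioning. Let $H_t=P$ for $t\le M$ and $H_t(\theta)=\delta\theta^2/2$ for $t>M$. Choose $\vartheta$ with $\int_0^{2M}H_t'(\vartheta)\,dt=y$, and put
\[
m(t)=\int_0^tH_s'(\vartheta)\,ds,\quad b=\vartheta y-\int H_t(\vartheta)\,dt,\quad G_t(\zeta)=H_t(\vartheta+\zeta)-H_t(\vartheta)-\zeta H_t'(\vartheta).
\]
Define the hatted versions likewise. Since $P-\hat P=O(\theta^4)$, we have $|\vartheta|\le CM^{-1/2}$, $b,\hat b\le225$, and
\[
|\vartheta-\hat\vartheta|\le CM^{-3/2},\qquad\TV(m-\hat m)\le CM^{-1/2},\qquad|b-\hat b|\le C/M .
\]
Conditioning tilts the non-Brownian part of $X$ by a Gaussian density and turns the Brownian part into a bridge. By Varadhan's lemma and the contraction principle, the rescaled conditioned path minus $m$ satisfies the LDP on paths $\phi$ vanishing at $0$ and $2M$. The rate is $J(\phi)=\int G_t^*(\dot\phi)\,dt=\int H_t^*(\dot m+\dot\phi)\,dt-b$, where $*$ is the Legendre transform. By Lemma~\ref{lem:hall} and symmetry, it suffices to show that if $J(\phi)\le a\le8$, then $\hat J\le a$ somewhere within $500\eps$ of $\phi$.

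By Fenchel duality, the minimum of $\hat J$ on that ball is
\[
\sup\nolimits_\zeta\Bigl(\int\zeta\,d\phi-\hat J^*(\zeta)-500\eps\TV(\zeta)\Bigr),
\]
where $\zeta$ ranges over functions of bounded variation modulo constants. Choose the constant so that $\int\hat G_t'(\zeta_t)\,dt=0$. Then $\hat J^*(\zeta)\ge\int\hat G_t(\zeta_t)\,dt$. Also $\zeta$ takes both signs or vanishes, so $\Theta=\|\zeta\|_\infty\le\TV(\zeta)$. It remains to prove that
\[
\Xi:=\int\zeta\,d\phi-\int\hat G_t(\zeta_t)\,dt-a\le500\eps\Theta .
\]

Suppose that $\Theta\ge M^{-1/4}$. The hypothesis $c(P,\hat P)<\eps$ gives, for all $x$ and $\theta$,
\[
\theta x-\hat P(\theta)\le I(x)(1+2\eps|\theta|),
\]
because some $\hat x$ with $\hat I(\hat x)\le I(x)$ lies within $2\eps I(x)$ of $x$. Put $\theta=\hat\vartheta+\zeta$ and $f=m+\phi$. Then
\[
\Xi=\int\theta\,df-\int\hat H_t(\theta)\,dt-\hat b-a+\int\theta\,d(\hat m-m)\le2\eps(a+b)\Theta+CM^{-1/2}(1+\Theta),
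\]
which suffices for large $M$.

Suppose that $\Theta<M^{-1/4}$ and $\Xi>0$. In this range $G_t(\zeta)$ and $\hat G_t(\zeta)$ both equal $(1+o(1))H_t''(0)\zeta^2/2$ as $M\to\infty$. Young's inequality $\int\zeta\,d\phi\le2a+2\int G_t(\zeta/2)$ then gives $\int\zeta^2\le C$. Using Young's inequality again,
\[
\Xi\le\int(G_t-\hat G_t)(\zeta_t)\,dt\le C(M^{-1}+\Theta^2)\int\zeta^2\le CM^{-1/4}\Theta .
\]
In the last step we used $\int\zeta^2\le C\sqrt M\,\Theta$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:compare}}

Let $t_i=i\ell$. Define a hybrid path $S^{(i)}$ that equals $S$ up to time $t_i$ and then has the increments of an independent $\hat S$, with $Z_{t_i}$ added at constant speed during $[t_i,t_{i+1}]$. Then $S^{(i)}=S$ on $[0,n]$ when $t_i\ge n$. Also $S^{(0)}-\hat S=O(\sqrt L)$ outside an event of probability $n^{-6}$.

To couple $S^{(i)}$ with $S^{(i-1)}$, condition on $\cF_{t_{i-1}}$, and give both paths the same increments of $\hat S^\circ$ after $t_i$. After subtracting these, both paths continue from time $t_{i+1}$ as Brownian motions of variance $\delta$. By~\eqref{eq:close}, after subtracting $\mu_{t_{i-1}}$ and changing time linearly, they are the processes $Y$ and $\hat Y$ of Lemma~\ref{lem:future}, with $\Gamma=\Gamma_{t_{i-1}}$. Couple them by that lemma. Given their values at $t_{i+1}$, couple the paths on $[t_{i-1},t_{i+1}]$ by Lemma~\ref{lem:window}. The variables $Z$ do not affect the LDPs.

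Glue all these couplings. At a given time $t\le n$, at most two of them contribute $510\eps L$. The earlier ones contribute at most
\[
C\sum_{j\le n}\Bigl(\frac L{j\ell}+\ell\Bigl(\frac L{j\ell}\Bigr)^{3/2}\Bigr)\le CL/\sqrt M,
\]
which is less than $\eps L$ for large $M$. The exceptional events have total probability at most $n^{-3}$.\qed

\section{Gauges for the third cumulant}\label{sec:gauge}

\subsection{A positive quadratic form}

For a bounded function $\xi$ on $\R$ and an interval $I$, write $\xi(I)=\int_I\xi$. Let $I_{r,u}$ be the interval with centre $r$ and length $u$. Define
\[
\cQ^a_t(\xi)=\int_0^a\int_{|r-t|<u/2}\Bigl(1+3\,\frac{r-t}u\Bigr)\frac{\xi(I_{r,u})^2}{u^3}\,dr\,du,\qquad\cQ=\cQ_0^\infty .
\]
The weight in this integral changes sign. Nevertheless the form is positive.

\begin{lemma}\label{lem:Q}
For bounded, compactly supported $\xi$ we have $0\le\cQ(\xi)\le C\|\xi\|_2^2$. The kernel of $\cQ$ on the diagonal is $3/(4s)$ for $s>0$, and $1/(4|s|)$ for $s<0$.
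\end{lemma}

\begin{proof}
Let $\Delta$ be the length of the convex hull of $\{0,s,s'\}$, and let $\lambda\in[0,1]$ be the relative position of $0$ in it, measured from the left. The kernel at $(s,s')$ is
\[
\int_\Delta^\infty(u-\Delta)\bigl(u^{-3}+3\Delta(\tfrac12-\lambda)u^{-4}\bigr)\,du=\frac{3-2\lambda}{4\Delta}.
\]
For $s>0$ put $f_+(s)=s^{-1}\int_0^s\xi$ and $f_-(s)=s^{-1}\int_{-s}^0\xi$. At the point $(s,-s')$ with $s,s'>0$, the kernel is $(3s+s')/(4(s+s')^2)$. Integrating by parts in both variables,
\[
4\cQ(\xi)=3\|f_+\|_2^2+\|f_-\|_2^2+2\iint k(s,s')f_+(s)f_-(s')\,ds\,ds',\qquad k=\frac{ss'(10s-2s')}{(s+s')^4}.
\]
Since $k$ is homogeneous of degree $-1$, its norm on $L^2(0,\infty)$ is at most $\int_0^\infty|k(s,1)|s^{-1/2}ds$, by~\cite[Theorem 319]{HLP}. Both $\int_0^\infty s^{1/2}(1+s)^{-4}ds$ and $\int_0^\infty s^{3/2}(1+s)^{-4}ds$ equal $\pi/16$. So the norm is at most
\[
\frac{8\pi}{16}+2\int_0^{1/5}s^{1/2}(2-10s)\,ds<\frac\pi2+\frac1{10}<\sqrt3 .
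\]
Hence $\cQ\ge0$. The upper bound follows from Hardy's inequality.
\end{proof}

Since $\frac34+\frac14=1$, the trace of $\cQ$ is exactly one per unit of logarithmic scale. This is what our coupling needs.

\subsection{Two gauges}

Let $d=2^p$ and $a=2^{p-q}$, where $2\le q<p$. We identify $\xi\in\R^d$ with the $d$-periodic function equal to $\xi_i$ on $(i-1,i]$, and write $\bar\xi$ for its mean. Let $\E_\gamma$ be expectation for standard Gaussian $\xi$.

\begin{definition}
A \emph{gauge} is a family of quadratic forms $\chi_0,\dots,\chi_d$ on $\R^d$, with $\chi_0=\chi_d=0$ and $\E_\gamma\chi_j=0$, such that
\begin{equation}\label{eq:gauge}
\sum_{i=1}^d\xi_i(\chi_i-\chi_{i-1})=\sum_{j=1}^{d-1}\chi_j\,(\xi_j-\xi_{j+1})=\sum_{i=1}^d\xi_i^3-d\bar\xi^3 .
\end{equation}
\end{definition}

If $\chi$ is a gauge, so is its reflection $-\chi_{d-j}(\check\xi)$, where $\check\xi_i=\xi_{d+1-i}$. Put
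\begin{gather*}
\cM=\frac1d\max_{j\le d}\Bigl(\sum_{i\le j}\xi_i\Bigr)^2,\qquad N=\int_{-a}^a\xi^2,\qquad\cQ_*=\cQ(\xi1_{[-a,a]}),\\
\cS_i=\int_0^a\frac{\min\{1,u\}}{u^3}\sup\bigl\{\xi(I)^2:|I|=u,\ I\cap[i-1,i]\ne\emptyset\bigr\}\,du .
\end{gather*}
Each of these is the square of a seminorm. By Lemma~\ref{lem:Q}, $\cQ_*\le CN$ and $\E_\gamma\cQ_*\le\log d+C$. Also $\xi_i^2\le\cS_i$.

\begin{lemma}\label{lem:gauges}
There are gauges $\chi^1,\chi^2$ such that, for all $i$ and $j$, with an absolute constant $C$,
\begin{align*}
&\chi^1_j\le\cQ_*+C4^q\cM,&&|\chi^1_i-\chi^1_{i-1}|\le C\cS_i+C4^q\cM,\\
&-|\xi|^2-C2^q|\xi|\sqrt\cM\le\chi^2_j\le N+C2^q|\xi|\sqrt\cM,&&|\chi^2_i-\chi^2_{i-1}|\le C\cS_i+C|\xi|^2/a .
\end{align*}
\end{lemma}

\begin{proof}
Unlabelled integrals are over one period. For periodic $Y$ put $\Br[Y]_t=\int_0^t(Y-\bar Y)$. Then $\int\xi\,d\Br[Y]=\int(\xi-\bar\xi)Y$ and $|\Br[Y]|\le2\int|Y|$. Let $\xi^u(r)=\xi(I_{r,u})/u$. Note that $\xi(I)^2\le Cd\cM$ whenever $|I|\le d$.

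For almost every $(r,u)$ we have $\partial_u\xi^u(r)=u^{-2}\int_{I_{r,u}}(t-r)\,d\xi(t)$. Also
\[
\int(\xi^u(r))^2\int_{I_{r,u}}d\xi(t)\,dr=u\int(\xi^u)^2(\xi^u)'=0 .
\]
Therefore $-\int\xi\,d\cQ^a=\int\cQ^a_t\,d\xi(t)=\int\xi^3-\int(\xi^a)^3$. With $Y=(\xi^a)^2+\xi^a\bar\xi+\bar\xi^2$, we have $\int(\xi^a)^3-d\bar\xi^3=\int(\xi-\bar\xi)Y^a$. So
\[
\chi^1_t=\cQ_0^a-\cQ^a_t+\Br[Y^a]_t
\]
satisfies~\eqref{eq:gauge}. The last term is $O(4^q\cM)$. Moreover $\cQ^a_t(\xi)$ differs by $O(2^q\cM)$ from the form $\cQ$ applied to $\xi(t+\cdot)1_{[-a,a]}$, and the latter is nonnegative by Lemma~\ref{lem:Q}. This gives the upper bound for $\chi^1$. Shifting $t$ by one changes the weight in $\cQ^a_t$ by $O(\min\{1,u\})$ in $L^1(dr)$, which gives the bound on increments.

Next let $R_t=\int_0^a(1-u/a)\xi(t+u)^2\,du$ and $\xi^-(t)=a^{-1}\int_{t-a}^t\xi$. Then $-\int\xi\,dR=\int\xi^3-\int\xi^2\xi^-$ and $\int\xi^2\xi^--d\bar\xi^3=\int(\xi-\bar\xi)(\xi+\bar\xi)\xi^-$. So
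\[
\chi^2_t=R_0-R_t+\Br[(\xi+\bar\xi)\xi^-]_t
\]
satisfies~\eqref{eq:gauge}. The bounds follow from $0\le R_t\le|\xi|^2$, $R_0\le N$, $\|\xi^-\|_2\le C2^q\sqrt\cM$ and $|\xi^-|^2\le|\xi|^2/a$.

In both cases the increments commute with cyclic shifts and sum to zero, so $\E_\gamma\chi_j=0$.
\end{proof}

We use $\chi^1$ for typical $\xi$, and $\chi^2$ for large $\xi$. Let $\phi=\phi_0(|\xi|^2/\Lambda)$, where $\phi_0$ is smooth with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\chi^+=\phi\chi^1+(1-\phi)\chi^2$, and let $\chi^-$ be its reflection. Define $\cE_i\ge0$ by
\[
\cE_i^2=1+4^q\cM+\cS_i+\sum_{A\in\{N,\,\cQ_*(\xi),\,\cQ_*(\check\xi)\}}\bigl(\sqrt A-\sqrt{\E_\gamma A}\bigr)_+^2 .
\]
Let $\eps\in(0,1)$. If $p$ is large in terms of $\eps$ and $q$, and $\Lambda\ge4a/\eps$, then Lemma~\ref{lem:gauges} gives, for all $i$ and $j$,
\begin{equation}\label{eq:pm}
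-|\xi|^2-C_{p,\Lambda}-E\le\pm\chi^\pm_j\le(1+\eps)\log d+E,\qquad|\chi^\pm_i-\chi^\pm_{i-1}|\le E,
\end{equation}
where $E=C_\eps\cE_i^2+C\eps|\xi|^21_{\{|\xi|^2>\Lambda\}}$.

\section{Transport of the third cumulant}\label{sec:transport}

Let $w^\alpha_t=x_1^\alpha+\dots+x_t^\alpha$ be the walk with i.i.d.\ steps distributed as $x^\alpha$. The walk $w^0$ is Gaussian. In this section $L=\log n$, and $C$ depends only on $\delta,K,c_1$.

\begin{proposition}\label{prop:smooth}
Let $\eps\in(0,1)$. For all small $\tau$, depending only on $\eps,\delta,K,c_1$, there is $\eta>0$ such that for large $n$ some coupling satisfies
\[
\E\bigl(\max\nolimits_{t\le n}|w^1_t-w^0_t|-\tau(c_1+C\eps)L\bigr)_+\le n^{-\eta}.
\]
\end{proposition}

We choose $q$, $p$, $\Lambda$, $1/\tau$ and $n$ large, in this order.

\subsection{Fields}

Take independent pairs $(g_i,g_i')$, $i\in\Z$. Fix $\alpha$, drop it from the notation, and write $\dot x_i=\partial_\alpha x_i$. Let $F$ be a smooth function of $(w_1,\dots,w_n)$ with bounded derivatives, and let $D_i=\partial/\partial x_i$. A \emph{field} is a random function $\chi$ on $\Z$. We write
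\[
\partial_\chi F=\sum_i(\chi_i-\chi_{i-1})D_iF=\sum_{t=1}^n(\chi_t-\chi_0)\frac{\partial F}{\partial w_t}.
\]
The field \emph{represents} a functional $\cL$ if $\cL(F)=\E\,\partial_\chi F$ for all such $F$.

\begin{lemma}\label{lem:field}
Uniformly in $\alpha$, the functional $\cL(F)=\sum_i\E\,\dot x_iD_iF$ is represented by a field with
\[
\E\bigl(\max\nolimits_{t\le n}|\chi_t-\chi_0|-r\bigr)_+\le n^{-\eta},\qquad r=\tau(c_1+C\eps)L .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:smooth}]
By mollification, the representation extends to every $F$ that is $1$-Lipschitz for the supremum norm. For such $F$, let $F^s(w)$ be the supremum of $F$ over the ball of radius $s$ around $w$. This is again $1$-Lipschitz, and $F^{s+h}(w)\ge F^s(w+h\mathbf v)$ whenever $\|\mathbf v\|_\infty\le1$. The function $\alpha\mapsto\E F^{(1-\alpha)r}(w^\alpha)$ is Lipschitz. Since $w^\alpha$ has a density, its derivative is at most
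\[
\E\bigl[\partial_\chi F^s-r\|\nabla F^s\|_1\bigr]\le n^{-\eta},\qquad s=(1-\alpha)r .
\]
Hence $\E F(w^1)-\E F^r(w^0)\le n^{-\eta}$. The claim is now Kantorovich duality~\cite{Vil} for the cost $(\|w-w'\|_\infty-r)_+$, whose potentials may be taken $1$-Lipschitz.
\end{proof}

The rest of this section proves Lemma~\ref{lem:field}.

\subsection{Estimates for one step}

Put $c_2=c_1+\eps$ and $b=\frac12\E x^2\dot x$. The variance of $g+\alpha\tau^{-1}\psi(\tau g)$ is $1+O(\tau^2)$, and its $\alpha$-derivative is $O(\tau^2)$. Hence
\[
\dot x=\tfrac12\sqrt{1-\delta}\,\tau\psi''(0)(g^2-1)+O(\tau^2(1+|g|^3))
\]
and
\begin{equation}\label{eq:xdot}
\E\dot x=\E x\dot x=0,\qquad|\dot x|\le\tau(c_2g^2+C),\qquad|b|\le\tau c_2 .
\end{equation}

Write $y=Y(g)$, and let $e^{-V}$ be the density of $y$. Then $V'(y)=(g+Y''/Y')/Y'$. By~\eqref{eq:psi}, $V'=O(1+|g|)$, $V'=g+O(\tau(1+g^2))$ and $V''=1+O(\tau(1+|g|))$. Extend $D$ to functions of $(y,g')$ as $\sqrt{1-\delta}\,\partial_y+\sqrt\delta\,\partial_{g'}$. Then $\E DG=\E\vartheta G$, where $\vartheta=\sqrt{1-\delta}\,V'(y)+\sqrt\delta\,g'$. With $\hat g=\sqrt{1-\delta}\,g+\sqrt\delta\,g'$,
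\begin{equation}\label{eq:theta}
\vartheta-x\text{ and }x-\hat g\text{ are centred and }O(\tau(1+g^2)),\qquad D\vartheta=1+O(\tau(1+|g|)).
\end{equation}
We can also integrate by parts in $g'$ alone. This replaces $\vartheta$ by $\gamma=g'/\sqrt\delta$, and commutes with factors that depend only on $g$.

If $f(g)=O(1+|g|^j)$ is centred and $j\ge1$, then $\E fG(x)=\E\tilde fG'(x)$, where
\[
\tilde f(g)=\sqrt{1-\delta}\,Y'(g)\,e^{g^2/2}\int_g^\infty f(s)e^{-s^2/2}ds=O(1+|g|^{j-1}).
\]
The function $\dot x-b(1-\delta)^{-1}(V'^2-V'')$ is $O(\tau^2(1+|g|^3))$ and is orthogonal to $1,x,x^2$. Applying this operation to it three times gives
\begin{equation}\label{eq:b1}
\E\dot xG(x)=b\,\E G''(x)+\E\,b_1(g)G'''(x),\qquad|b_1|\le C\tau^2 .
\end{equation}

\subsection{Decomposition into bands}

A \emph{shift} $\omega$ consists of an integer $k_1$ among the first $p$ integers above $\log_2(\tau L)$, and an integer $\nu$ modulo $2^{\lceil\log_2n\rceil+p}$. We write $\av$ for the uniform average over shifts. The blocks of level $k$ are the sets $\nu+2^kj+\{1,\dots,2^k\}$, $j\in\Z$. Let $k_*$ be the least integer congruent to $k_1$ modulo $p$ with $2^{k_*}\ge n$. The \emph{bands} are the integers $k=k_1,k_1+p,\dots,k_*-p$. For a block $J$ put $\partial_J=|J|^{-1}\sum_{i\in J}D_i$.

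By~\eqref{eq:b1} and telescoping, $\cL=\cL_1+b\cL_2+\cL_3$, where
\begin{align*}
\cL_1(F)&=\sum_{J\text{ of level }k_1}\ \sum_{i\in J}\E\,\dot x_i(D_i-\partial_J)F,\\
\cL_2(F)&=\sum_{\text{bands }k}\ \sum_{J\text{ of level }k+p}\E\Bigl(\sum_{I\subset J\text{ of level }k}|I|\partial_I^3-|J|\partial_J^3\Bigr)F,\\
\cL_3(F)&=\sum_{J\text{ of level }k_1}\ \sum_{i\in J}\E\bigl[b(D_i-\partial_J)^2\partial_JF+b_1(g_i)D_i^3\partial_JF\bigr]+b\sum_{J\text{ of level }k_*}|J|\,\E\partial_J^3F .
\end{align*}
For each shift we construct a field representing $\cL$. At the end we average these fields.

Let $J$ have level $k+p$, with sub-blocks $I_1,\dots,I_d$ of level $k$. Define $\xi^J\in\R^d$ by $\xi^J_j=2^{-k/2}\sum_{i\in I_j}x_i$. Define $\Theta^J$, $\hat\xi^J$ and the operators $\sD_j$ in the same way from $\vartheta_i$, $\hat g_i$ and $D_i$.

For a fixed position $t$, let $\xi^k,\Theta^k,\hat\xi^k$ refer to the block of level $k+p$ containing $t$. Let $\cE^k=\cE_i(\xi^k)$, where $I_i\ni t$. Put
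\[
A_k(x)=2^{-k}\Bigl(\sum_{|i-t|\le2^k}|x_i|\Bigr)^2 .
\]
Hardy's inequality, and a splitting of $x$ at distance $2^k$ from $t$, give
\begin{equation}\label{eq:hardy}
\sum_{k\ge0}A_k(x)\le C|x|^2,\qquad|\xi^k|^2\le2A_k(x)+2\sum_{2^k<|i-t|\le2^{k+p}}x_i^2 .
\end{equation}
In particular $\sum_k|\xi^k|^2\le C|x|^2$, where the sum is over bands. Finally, let $u_k$ be the largest of $2^{-k/2}|\sum_{i\in I}g_i'|$ over the two halves $I$ of the block of level $k+1$ containing $t$.

\begin{lemma}\label{lem:prob}
Outside an event of probability $n^{-5}$, for all $0\le t\le n$ and all shifts:
\begin{enumerate}[(a)]
\item $\sum_k|\xi^k|^21_{\{|\xi^k|^2>\Lambda\}}\le CL$ and $\sum_k|\xi^k|^2\le C_pL$;
\item $\sum_k(|\Theta^k-\xi^k|^2+|\xi^k-\hat\xi^k|^2)\le C_p\tau L$ and $|\sD_j\Theta^k_j-1|\le C\sqrt\tau$;
\item $\av\sum_k(\cE^k)^2\le C(2^{-q}+4^q/p)L$;
\item $\sum_{|i-t|\le L}(g_i^2+g_i'^2)\le CL$ and $\sum_{0\le k\le k_*}u_k^2\le CL$.
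\end{enumerate}
For each shift, outside a further event of probability $n^{-\eta}$, all blocks $J$ meeting $[0,n]$ satisfy:
\begin{enumerate}[(e)]
\item $|\xi^J|^2\le2(k_*-k)\log2+\eps L$ at level $k+p$, and $\sum_{i\in J}g_i^2\le(2+\eps)L$ at level $k_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vector $x$ is a $C$-Lipschitz function of a standard Gaussian vector. So a nonnegative $\lambda$-Lipschitz function $f$ of $x$ has variance at most $C\lambda^2$, and satisfies $f^2\le2\E f^2+C\lambda^2s$ with probability at least $1-e^{-s}$. There are $e^{O(L)}$ positions, shifts and sets of bands, so we can take $s=CL$ and a union bound.

By~\eqref{eq:hardy}, this gives $\sum_{k\in\mathcal K}|\xi^k|^2\le C(L+d|\mathcal K|)$ for every set $\mathcal K$ of bands. Taking $\mathcal K=\{k:|\xi^k|^2>\Lambda\}$ with $\Lambda\ge2Cd$ proves (a). Part (d) is proved in the same way, using $u_k^2\le2A_{k+1}(g')$.

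For (b), test the vector $(\Theta^k-\xi^k)_k$, of dimension at most $C_pL$, against a $\frac12$-net of the unit sphere. Each test is a sum $\sum h_i(\vartheta_i-x_i)$ with $|h|\le C$ and $\|h\|_\infty\le C(\tau L)^{-1/2}$. By~\eqref{eq:theta} and Bernstein's inequality, it is at most $C\tau(\sqrt s+s/\sqrt{\tau L})$ with probability at least $1-e^{-s}$. Take $s=C_pL$. The same applies to $\xi^k-\hat\xi^k$. The last bound in (b) follows from~\eqref{eq:theta}, since the average of $|g_i|$ over a block of length at least $\tau L$ is at most $C/\sqrt\tau$.

For (c), the variance bound and Doob's inequality give $\E(\cE^k)^2\le C4^q$. So $f=(\av\sum_k(\cE^k)^2)^{1/2}$ has $\E f^2\le C4^qL/p$. Moreover
\[
|f(x)-f(x')|^2\le\av\sum\nolimits_k(4^q\cM+\cS_i+CN)(\xi^k(x-x')).
\]
At $\xi^k(x)$ we have $\cM\le A_{k+p}$ and $\cS_i\le C\sum_{j\ge0}2^{-j}A_{k+j}+CN$. The term $N$ accounts for intervals that wrap around the ends of the block. Also $N\le2A_k+2\sum x_i^2$, where the sum is over those $i$ with $2^k<|i-t|\le2^{k+p}$ that lie in the first or last $a$ sub-blocks. For given $i$ and $k$, the latter happens for a fraction at most $2^{1-q}$ of the values of $\nu$. A given $k$ is a band for at most one value of $k_1$. By~\eqref{eq:hardy}, the squared Lipschitz constant of $f$ is at most $C(2^{-q}+4^q/p)$, and (c) follows.

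For (e), use the chi-square tail for $|\hat\xi^J|^2$, a union bound over the $O(2^{k_*-k})$ blocks, and (b). At level $k_1$ use the chi-square tail with $2^{k_1}\le2^{p+1}\tau L$ degrees of freedom.
\end{proof}

From now on we work outside these exceptional events. Call a nonnegative quantity depending on $t$ and $\omega$ \emph{negligible} if it is bounded by a quantity whose average over shifts is at most $C\eps L$, for all $0\le t\le n$. By (a) and (c), the sum over bands of the error $E$ in~\eqref{eq:pm} is negligible.

\subsection{The bands}

Fix a block $J$ of level $k+p$, and drop the superscript $J$. Let $\nabla_j=\partial_{I_j}-\partial_{I_{j+1}}=2^{-k/2}(\sD_j-\sD_{j+1})$. This is the derivative along the tent of height one at the node between $I_j$ and $I_{j+1}$. So a vector $(\chi_j)$ defines, by linear interpolation, a field supported in $J$.

\begin{lemma}\label{lem:switch}
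Let $\lambda\in[-1,1]$ be any function of the sums of $x$ over blocks of level $k+p$. The term of $\cL_2$ indexed by $J$ is represented by $\frac{1+\lambda}2\chi^+(\xi)+\frac{1-\lambda}2\chi^-(\xi)$, plus a field supported in $J$ and bounded by
\begin{equation}\label{eq:err}
C_p\bigl(|\xi||\Theta-\xi|+|\Theta-\xi|^2+\max\nolimits_j|\sD_j\Theta_j-1|+1_{\{|\xi|^2>\Lambda\}}\bigr).
\end{equation}
It is also represented by $\chi^1(\xi)$ plus such a field.
\end{lemma}

\begin{proof}
Substituting the commuting operators $\sD_j$ in~\eqref{eq:gauge} shows that the term equals $\E\sum_j\chi^1_j(\sD)\nabla_jF$. Integrate by parts twice and use $\E_\gamma\chi_j^1=0$. This gives the second claim.

Let $\chi'$ be another gauge. Then $\sum_j(\chi_j'-\chi^1_j)(\xi_j-\xi_{j+1})=0$, and the linear forms $\xi_j-\xi_{j+1}$ are independent. By exactness of the Koszul complex,
\[
\chi'_j-\chi^1_j=\sum\nolimits_lA_{jl}(\xi)(\xi_l-\xi_{l+1}),
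\]
with $A$ antisymmetric and linear in $\xi$. Gaussian integration by parts gives $\sum_l(\sD_l-\sD_{l+1})A_{jl}=\E_\gamma(\chi_j'-\chi_j^1)=0$.

Let $\Phi$ be a product of $(1\pm\lambda)/2$ and either $\phi$ or $1-\phi$. By antisymmetry,
\[
\E\sum\nolimits_{j,l}\Phi A_{jl}(\sD_l-\sD_{l+1})\nabla_jF=0 .
\]
Integrate $\sD_l-\sD_{l+1}$ by parts. It does not act on $\lambda$, and $|\xi||\nabla\phi|\le C1_{\{|\xi|^2>\Lambda\}}$. So $\Phi(\chi'-\chi^1)$, plus a field bounded by~\eqref{eq:err}, represents zero. Add these identities for $\chi^1$, $\chi^2$ and their reflections.
\end{proof}

By Lemma~\ref{lem:prob}(a),(b), the sum of~\eqref{eq:err} over bands is at most $C_p(\sqrt\tau+1/\Lambda)L$, which is negligible. We call the other part of the field in Lemma~\ref{lem:switch} its \emph{main part}.

\emph{Blocks containing the origin.} In these blocks we use $\chi^1$. The sum of their main parts at position $0$, over the bands above any given one, is a centred quadratic form in $x$ with norm at most $C_p$ and rank at most $C_pL$. By the Hanson--Wright inequality~\cite{RV}, all these sums are at most $\eps L$ in absolute value, outside an event of probability $n^{-\eta}$.

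Outside another such event, $C_p|\xi^J|^2\le\eps L$ for all blocks $J$ containing $0$, for any prescribed $C_p$. The main parts are linear on sub-blocks. Hence the main parts of the bands $k'\ge k$ sum to at most $2\eps L$ in absolute value, throughout the block of level $k+p$ containing $0$.

\emph{The other blocks.} We choose $\lambda$ recursively, from the top band downwards. Let $e$ be the sum of the main parts of the bands above $k$, and put
\[
r_k=2\eps L+(1+\eps)(k_*-k-p)\log2 .
\]
Let $\lambda r_k$ be the point of $[-r_k,r_k]$ nearest to the value of $e$ at the left end of $J$. This depends only on sums over blocks of level $k+p$, as Lemma~\ref{lem:switch} requires. By Lemma~\ref{lem:prob}(e), $|\xi^J|^2+C_{p,\Lambda}\le2r_k$ for large $n$.

We use the following elementary fact. If $|\lambda|\le1$, $s\ge0$, and $-2r-E\le\pm\chi^\pm\le s+E$, then
\begin{equation}\label{eq:feedback}
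\bigl|\lambda r+\tfrac{1+\lambda}2\chi^++\tfrac{1-\lambda}2\chi^-\bigr|\le r+s+E .
\end{equation}
By~\eqref{eq:pm}, this applies with $r=r_k$ and $s=(1+\eps)\log d$, so that $r+s=r_{k-p}$. Thus, at a position $t\in J$, the distance from the new sum to $[-r_{k-p},r_{k-p}]$ exceeds the distance from $e(t)$ to $[-r_k,r_k]$ by at most $E$ plus the oscillation of $e$ on $J$.

The main part of a band $k'$ oscillates by at most its own $E$ on the sub-block containing $t$. On the smaller blocks containing $t$, its oscillation decreases geometrically. The same holds for blocks containing the origin, whose total contribution to these oscillations is at most $C\eps L$. So the sum of all the oscillations, including that on the block of level $k_1$, is negligible.

Start the recursion at the highest band in which the block of $t$ does not contain $0$. We conclude that the sum $e$ of all main parts satisfies
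\begin{equation}\label{eq:e}
|e(t)|\le(1+4\eps)L+\text{negligible},\qquad|e(0)|\le\eps L .
\end{equation}

\subsection{The finest blocks}

Let $J$ have level $k_1$, and view it as a cycle of length $d_1=2^{k_1}$. Put $a_1=2^{-q}d_1$. For $i\in J$, let $O_i$ be the function on the cycle that jumps from $-\frac12$ to $\frac12$ at step $i$ and returns linearly to $0$ over $a_1$ steps on each side. Put $f_i=\tau c_2(g_i^2-1)$ and
\[
\chi^\pm=\sum_{i\in J}\bigl(\dot x_iO_i\mp f_i|O_i|\bigr),
\]
minus the value of this sum at the left end of $J$. By~\eqref{eq:xdot}, $|\dot x_i|\le f_i+C\tau$. Therefore
\begin{equation}\label{eq:fine}
-\tau c_2\sum_{i\in J}g_i^2-C\tau d_1\le\pm\chi^\pm\le\tau c_2N_1+C\tau d_1,
\end{equation}
where $N_1$ is the sum of $g_i^2$ over the $i\in J$ within $a_1+1$ of its ends. By Lemma~\ref{lem:prob}(d), $\av N_1\le C2^{-q}L$. So $N_1$ and $d_1$ are negligible.

Let $\lambda\in[-1,1]$ depend only on sums over blocks of level $k_1$. We claim that $\frac{1+\lambda}2\chi^++\frac{1-\lambda}2\chi^-$ represents the term of $\cL_1$ indexed by $J$, up to $\tau$ times a negligible field.

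The difference between the two functionals consists of two sums of the form $\E\lambda'\sum_if_i'\partial_{h_i}F$. Here $\lambda'\in\{1,\lambda\}$, and $f'_i$ is $\dot x_i$ or $f_i$. Each $h_i$ is supported in $J$, with increments $O(1/a_1)$. Let $\gamma(h)=\sum_j(h_j-h_{j-1})\gamma_j$, and let $\bar\gamma$ be the mean of $\gamma_j$ over $J$. We integrate $\E\lambda'\tilde f_i'(D_i-\partial_J)\partial_{h_i}F$ by parts in two ways. First we move $D_i$ using $y_i$ and $\partial_J$ using $g'$. Second we move $\partial_{h_i}$ using $g'$. Neither $D_i-\partial_J$ nor $\partial_{h_i}$ acts on $\lambda'$, so
\[
\E\lambda'f_i'\partial_{h_i}F=\E\lambda'\tilde f_i'\bigl(\gamma(h_i)(D_i-\partial_J)+\bar\gamma\,\partial_{h_i}\bigr)F .
\]
Since $|\tilde f_i'|\le C\tau(1+|g_i|)$, the sum over $i$ of the right side is represented by a field supported in $J$ and bounded by
\begin{equation}\label{eq:edge}
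C2^q\tau\bigl(d_1+A_{k_1}(g)+A_{k_1}(g')\bigr).
\end{equation}
By Hardy's inequality and Lemma~\ref{lem:prob}(d), the average over $k_1$ of $A_{k_1}(g)+A_{k_1}(g')$ is at most $CL/p$. This proves the claim.

Put $r=\tau c_2(1+4\eps)L$. Let $\lambda r$ be the point of $[-r,r]$ nearest to the value of $be$ at the left end of $J$. By Lemma~\ref{lem:prob}(e), the left side of~\eqref{eq:fine} is at least $-2r$. So \eqref{eq:feedback}, \eqref{eq:e} and $|b|\le\tau c_2$ show that $\cL_1+b\cL_2$ is represented by a field bounded by $r$ plus $\tau$ times a negligible quantity. At position $0$ the term $r$ can be omitted. Indeed, outside an event of probability $n^{-\eta}$, the block of level $k_1$ containing $0$ has $\sum g_i^2\le\eps L$.

\subsection{The remainder, and proof of Lemma~\ref{lem:field}}

In $\cL_3$ we integrate by parts in $g'$ only. The first term is represented on $J$ by the field with increments $b\bar\gamma(\gamma_i-\bar\gamma)$, which is bounded by~\eqref{eq:edge}. The last term is represented by at most two ramps of height at most $C\tau(1+u^2)$, each with $u$ a standard Gaussian. These are at most $\tau\eps L$ outside an event of probability $n^{-\eta}$.

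For the middle term, let $\partial_k$ denote $\partial_J$ for the block $J\ni i$ of level $k$. Then
\[
D_i^3\partial_{k_1}=\sum_{0\le k<k_*}\bigl(\partial_k^3\partial_{k\vee k_1}-\partial_{k+1}^3\partial_{(k+1)\vee k_1}\bigr)+\partial_{k_*}^4 .
\]
The $k$th summand is $\partial_k-\partial_{k+1}$ times a sum of at most four products of three derivatives. In each product, two derivatives have level $k$ or $k+1$, and one has level $k\vee k_1$ or $(k+1)\vee k_1$. The direction $\partial_k-\partial_{k+1}$ is a tent of height at most one on the block of level $k+1$.

Integrating the three derivatives by parts gives a Hermite polynomial bounded by $C2^{-k}(1+u_k^2)\sqrt{L/2^{k_1}}$, by Lemma~\ref{lem:prob}(d). Sum over the $2^{k+1}$ values of $i$ in the block, and then over $k$. Treat $\partial_{k_*}^4$ in the same way. The resulting field is bounded by
\[
C\tau^2\sqrt{L/2^{k_1}}\sum\nolimits_k(1+u_k^2)\le C\tau^{3/2}L\le\tau\eps L .
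\]

Thus for each shift we have a field representing $\cL$. Outside an event of probability $O(n^{-\eta})$, it satisfies
\[
|\chi_t-\chi_0|\le\tau(c_1+C\eps)L+\tau\cdot\text{negligible}\qquad\text{for all }1\le t\le n .
\]
Each field is bounded by a sum of polynomials of degree at most three in standard Gaussians, and $\max_t|\chi_t-\chi_0|$ has $L^2$ norm at most a power of $L$. So the exceptional events contribute $O(n^{-\eta/3})$ to the expectation. Average the fields over all shifts and decrease $\eta$. This proves Lemma~\ref{lem:field}.\qed

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:finite}(b)}]
Given $\eps$, take $\delta$ and $K$ from Lemma~\ref{lem:walk}. Apply Proposition~\ref{prop:smooth} with its parameter so small that the term $C\eps$ there is at most the present $\eps$. Take $\tau$ small enough for both results, with $\tau^{-2}$ an integer.

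At multiples of $\tau^{-2}$, the processes $\hat S$ and $W$ have the laws of $w^1/\tau$ and $w^0/\tau$. Between these times both move by $O(\sqrt{\log n})$, outside an event of probability $n^{-3}$. Glue this coupling to that of Proposition~\ref{prop:compare}. On the events of probability $O(n^{-3})$, use the Cauchy--Schwarz inequality and $\|\Delta_n\|_2=O(n)$. We get
\[
\E\bigl(\Delta_n-(c+(C_0+3)\eps)\log n\bigr)_+\le n^{-\eta}
\]
for some $\eta>0$. Since $C_0$ is absolute, this suffices.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:wip}}]
By Brownian scaling, $\sqrt n\,\cW(B_n,W)$ is the infimum of $\E\Delta_n$ over couplings. Apply Theorem~\ref{thm:finite}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:asip}}]
The lower bound follows from Theorem~\ref{thm:finite}(a) and the Borel--Cantelli lemma along $n=2^k$.

For the upper bound, divide time into consecutive intervals $J_1,J_1',J_2,J_2',\dots$, with $|J_k|=\lceil e^{k^2}\rceil$ and $|J_k'|=\lceil e^k\rceil$. On each interval apply Theorem~\ref{thm:finite}(b) conditionally on the past. Use $\eps=1$ on $J_k'$. On $J_k$ use $\eps=\eps_k$, tending to $0$ slowly enough that the failure probabilities are summable. The Brownian pieces are independent, and form a Brownian motion $\tilde W$. Almost surely, the increments of $S-\tilde W$ from the left endpoint are at most $(c+o(1))k^2$ on $J_k$, and $O(k)$ on $J_k'$.

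Let $e_k$ be the increment of $S-\tilde W$ over $J_{k-1}'\cup J_k$, replaced by $0$ if its absolute value exceeds $(c+1)k^2$. Almost surely this replacement happens only finitely often. Add $e_k$ to $\tilde W$ at constant speed during $J_k'$, and call the result $\hat W$. Then $|S-\hat W|\le(c+o(1))k^2$ on $J_k\cup J_k'$, where $\log t\ge(k-1)^2$.

The variable $e_k$ is known at the start of $J_k'$. So, given the past, the increments of $\hat W$ on $J_k'$ are within total variation distance $Ck^2e^{-k/2}$ of Brownian increments. Conditional maximal couplings give a Brownian motion $W$ that has the same increments as $\hat W$ on all but finitely many intervals. Hence $W-\hat W$ is almost surely bounded, and $\limsup_{t\to\infty}|S_t-W_t|/\log t\le c$.
\end{proof}

\end{document}
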